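\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Ma}{\mathcal M}
\newcommand{\Na}{\mathcal N}
\newcommand{\Oa}{\mathcal O}
\newcommand{\Va}{\mathcal V}
\newcommand{\DD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Exact transport maps for several-matrix models]{Exact transport maps for several-matrix models\\ at arbitrary coupling}
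\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct exact transport maps from independent GUE or GOE spectra to the eigenvalues of several-matrix models with analytic potentials, without assuming that the interaction is small. The map applies a single random function to all the eigenvalues of a spectral band. This function differs from the macroscopic transport by a term of order $1/N$ in every $C^m$ norm, with tails lighter than any power. The result holds for all uniformly convex invariant potentials. Without convexity it holds, after conditioning on an auxiliary variable, in every non-critical phase and for any number of cuts. This extends the approximate transport theorem of Figalli and Guionnet, which was perturbative and had an error $N^{\eta-1}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The local statistics of the eigenvalues of a large random matrix are expected to be those of the Gaussian ensemble with the same symmetry. One way to prove this is to exhibit the spectrum as the image of a Gaussian spectrum under a map which is nearly affine on small scales. Such a map compares all the eigenvalues at once, in the bulk and at the edges. For $\beta$-ensembles this approach was introduced by Bekerman, Figalli and Guionnet \cite{BFG} and by Shcherbina \cite{Sh}; see \cite{Bek} for several cuts.

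Figalli and Guionnet \cite{FG} extended it to $d$ matrices confined by uniformly convex potentials $W_k$ and coupled by an interaction $aV$. For $|a|$ small, \cite[Theorem 2.5]{FG} gives a map $T_0+T_1/N$ which sends the eigenvalues of the decoupled model to those of the coupled one, up to an error $N^{\eta-1}$. The correction $T_1$ has size $O(\log N)$, and its Lipschitz constant is bounded by a small power of $N$. The smallness of $a$ is needed to expand the integral over the eigenvectors. The expectation from physics, recalled in \cite{FG}, is that universality persists until a phase transition occurs.

Later work has taken two other directions. Guionnet, Huang and Wang \cite{GHW} proved bulk universality for noncomposite polynomials in independent Wigner matrices, using the characterization of the sine process in \cite{BH}. Their theorem is not perturbative, but it concerns independent matrices and one microscopic window. Maps between the laws of the matrices themselves have been studied in free probability \cite{GS14,DGS}, and Jekel, Nikitopoulos and Parraud \cite{JNP} expanded them in $1/N^2$ for potentials close enough to quadratic. These maps mix eigenvalues and eigenvectors, so they do not compare local statistics. To our knowledge, \cite{FG} has remained the strongest transport theorem for the eigenvalues of several-matrix models.

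In this paper we remove both the smallness assumption and the error term. For a uniformly convex invariant potential of any strength, we construct a map which transports $d$ independent Gaussian spectra exactly onto the joint law of the eigenvalues. Its correction is of order $1/N$ in every $C^m$ norm, with no logarithmic loss. For a general potential we prove the same statement for the components of a mixture, in every phase which is not critical. Some such restriction is unavoidable, since the conclusion can fail at critical points (Remark \ref{rem:sharp}). On two points we obtain less than \cite{FG}. We take the $W_k$ real analytic rather than $C^{36}$, and we do not estimate the derivatives of the correction with respect to the whole configuration.

We do not expand any integral over the eigenvectors. We first run the heat flow backward for a fixed time, which represents the model as the endpoint of a matrix Brownian motion. We then unfold the eigenvalues along the macroscopic flow and regard the unfolded points as the spectrum of a new matrix. The main observation is that the Fokker--Planck equation of this new matrix is uniformly parabolic on Gaussian space, with coefficients that are smooth uniformly in $N$. The density of the unfolded spectrum is therefore approximated to all orders by symmetric polynomials of low degree. The gradient of such a polynomial moves all the eigenvalues by one smooth function, and this yields the map.

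Several ingredients come from earlier work. The reverse heat flow was used for Wigner matrices in \cite{EPRSY}, and stochastic representations of Hamilton--Jacobi equations give operator norm bounds in \cite{DJ}. Comparing Dyson Brownian motion with a moving reference ensemble is an idea of \cite{LSSY}. We also use the convexification by linear statistics of \cite{BEY}, the ultracontractivity argument of Davies and Simon \cite{DS}, the heat flow map of Kim and Milman \cite{KM}, and Caffarelli's contraction theorem \cite{Caf}, which was applied to Dyson Brownian motion in \cite{Wu}. Transferring strong convergence through a matrix diffusion goes back to \cite{GS09}.

\section{Statement of the results}

Let $\Ha_n$ be the space of $n\times n$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, and let $\tr=\frac1n\Tr$. We equip $\Ha_n$ with the scalar product
$$\langle X,Y\rangle:=\frac{\beta n}{2}\Tr(XY),$$
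and a product of such spaces with the sum of these scalar products. The norm $|\cdot|$, gradients, Hessians and Laplacians refer to this structure. A standard Gaussian vector $G$ is then a tuple of independent GOE or GUE matrices with limiting spectrum $[-2,2]$. We use the following notation.
\begin{itemize}
\item[-] $\|X\|$ is the largest operator norm of the components of $X$.
\item[-] $(\Gamma_s)_{s\ge0}$ is a standard Brownian motion in $\Ha_N^d$.
\item[-] $\G_n$ is the law of the ordered eigenvalues of $G\in\Ha_n$.
\item[-] $\mu_A$ is the empirical spectral measure of $A$, $\sigma_s$ is the semicircle law of variance $s$, and $\sigma:=\sigma_1$.
\item[-] $c,C$ are positive constants independent of $N$, and $N$ is always large enough.
\end{itemize}
We study the probability measure on $\Omega:=\{X\in\Ha_N^d:\|X\|\le M\}$ given by
\begin{equation}\label{model}
d\PP^N:=\frac{1}{Z_N}e^{-H(X)}dX,\qquad
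H(X):=\frac{\beta N^2}{2}\Big(\sum_{k=1}^d\tr W_k(X_k)+\tr^{\otimes r}V(X,B)\Big).
\end{equation}
Up to normalization this is the model of \cite{FG}. We write $P^N$ for the joint law of the ordered eigenvalues of $X_1,\dots,X_d$.

\begin{hypo}\label{hypo} Throughout the paper:
\begin{itemize}
\item Each $W_k$ is real analytic in a neighborhood of $[-M,M]$.
\item $B$ is a tuple, of fixed length, of deterministic matrices in $\Ha_N$ with $\|B\|\le1$.
\item $V=\sum_q c_q\,q_1\otimes\dots\otimes q_r$ is a series in non-commutative monomials, with real coefficients if $\beta=1$, and $H$ is real valued. For some $R>M$ we have $\|V\|_R:=\sum_q|c_q|R^{\deg_Xq}<\infty$, where $\deg_X$ is the total degree in $X$.
\end{itemize}
\end{hypo}

The following definition describes the transport maps that we construct.

\begin{defn}\label{def:sg}
Consider a family of measures $P$, each of which is the law of $d$ increasing $N$-tuples $\lambda$ for some $N$. The family is \emph{smoothly Gaussian} if the following holds for each member, with constants uniform in the family. The labels of each tuple are cut into consecutive blocks $\alpha$, called bands, of sizes $n_\alpha\ge cN$. There are diffeomorphisms $T_0^\alpha$ of $\R$ with $(T_0^\alpha)'\ge c$ and $\|(T_0^\alpha)'\|_{C^m}\le C_m$ for all $m$. With $\G:=\bigotimes_\alpha\G_{n_\alpha}$ we have:

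\smallskip
(T1) There is a measurable map $T$ with $T_\#\G=P$, of the form
$$T(x)_i^\alpha=T_0^\alpha\Big(x_i^\alpha+\frac1N\varphi_x^\alpha(x_i^\alpha)\Big),\qquad \varphi_x^\alpha\in C^\infty(\R),$$
such that for all $m,D\ge1$
\begin{equation}\label{tail}
\G\Big(\max_\alpha\|\varphi^\alpha_x\|_{C^m(\R)}>u\Big)\le C_{m,D}\,u^{-D}\qquad\forall\,u\in[1,N].
\end{equation}

(T2) The unfolded eigenvalues $\hat\lambda_i^\alpha:=(T_0^\alpha)^{-1}(\lambda_i^\alpha)$ have a density $\rho=h+\tilde h$ with respect to $\G$, where $h,\tilde h\ge0$ and, for some $q>1$ and all $D$,
$$\|\tilde h\|_{L^1(\G)}\le Ce^{-N^c},\qquad \|h\|_{L^q(\G)}\le C,\qquad
\inf_{p\in\mathcal P_K}\|h-p\|_{L^q(\G)}\le C_DK^{-D}\quad(1\le K\le N).$$
Here $\mathcal P_K$ is the space of polynomials of degree at most $K$ that are symmetric in the variables of each band.
\end{defn}

Our first main result concerns convex potentials.

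\begin{thm}\label{thm:convex}
Let $V=V_0+V_1$, where $V_0$ does not involve $B$, and let $H^0$ be given by \eqref{model} with $V_0$ in place of $V$. Assume that $\Hess H^0\ge c_0>0$ on $\Omega$ for all $N$, and that $M\ge M_0$, where $M_0$ depends only on $d$, $c_0$ and $\sup_N\|\nabla H^0(0)\|$. There is $a_0>0$ such that, if $\|V_1\|_R\le a_0$, the laws $P^N$ are smoothly Gaussian with one band per matrix, that is, with $\G=\G_N^{\otimes d}$.
\end{thm}

The setting of \cite{FG} is $V_0=0$. Even there the exactness of $T$ and the estimate \eqref{tail} are new, and the distribution of $B$ need not have an expansion in $1/N$ or a limit. Accordingly, $T_0$ may depend on $N$. The size of $V_0$ is not restricted: one may take $W_k(x)=x^2/2$ and $V_0=g(X_1+X_2)^4$ with any $g\ge0$.

A general model may have several phases. Let $(\mathbf x,\mathbf b)$ be self-adjoint elements of a $C^*$-algebra with a faithful tracial state $\tau$. A \emph{neighborhood} of $(\mathbf x,\mathbf b)$ is a set of matrix tuples defined by finitely many conditions
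$$\big|\tr p(X,B)-\tau(p(\mathbf x,\mathbf b))\big|+\big|\,\|p(X,B)\|-\|p(\mathbf x,\mathbf b)\|\,\big|<\eps,$$
with $p$ a polynomial. We call $(\mathbf x,\mathbf b)$ a \emph{phase} if $\limsup_N\PP^N((X,B)\in\mathcal U)>0$ for each neighborhood $\mathcal U$. A probability measure on $\R$ is \emph{regular} if its support is a finite union of disjoint intervals $[e_-,e_+]$, on each of which its density is $\sqrt{(x-e_-)(e_+-x)}$ times a function that is positive and analytic near $[e_-,e_+]$. The phase is \emph{non-critical} if, for each $k$, the law of $\mathbf x_k$ is regular and $\|\mathbf x_k\|<M$. All these conditions are macroscopic.

\begin{thm}\label{thm:general}
Let $W_k$ and $V$ be any potentials satisfying Hypothesis \ref{hypo}. Every non-critical phase has a neighborhood $\mathcal U$ for which there is a decomposition into nonnegative measures
$$\PP^N=\int\PP^N_A\,dm_N(A)+\PP^N_{\rm rest},\qquad \PP^N_{\rm rest}\big((X,B)\in\mathcal U\big)\le e^{-cN},$$
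where the $\PP_A^N$ are probability measures whose eigenvalue laws form a smoothly Gaussian family. There is one band for each interval of the spectrum of each $\mathbf x_k$.
\end{thm}

If $(X,B)$ converges strongly in probability to a non-critical phase, the total mass of $\PP^N_{\rm rest}$ thus tends to zero. The variable $A$ records, among other things, the number of eigenvalues in each band.

\begin{cor}\label{cor:univ}
For a smoothly Gaussian family the following hold.
\begin{itemize}
\item[(1)] One can couple $\hat\lambda$ with $x\sim\G$ so that, for all $\theta\in(0,1)$ and $D$, with probability at least $1-C_{\theta,D}N^{-D}$,
$$|\hat\lambda_i^\alpha-x_i^\alpha|\le N^{\theta-1},\qquad
\Big|\frac{\hat\lambda_j^\alpha-\hat\lambda_i^\alpha}{x_j^\alpha-x_i^\alpha}-1\Big|\le N^{\theta-1}\qquad\forall\,\alpha,\ i\ne j.$$
\item[(2)] If $|f|\le1$ and $f$ is $1$-Lipschitz for the supremum norm, then
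\begin{gather*}
\Big|\E_Pf\big((\log(\hat\lambda_j^\alpha-\hat\lambda_i^\alpha))_{\alpha,i<j}\big)-\E_\G f\big((\log(x_j^\alpha-x_i^\alpha))_{\alpha,i<j}\big)\Big|\le CN^{-1},\\
\big|\E_Pf(N^{2/3}\hat\lambda)-\E_\G f(N^{2/3}x)\big|\le CN^{-1/3}.
\end{gather*}
\item[(3)] For every Borel set $\mathcal E$, $\ P(\hat\lambda\in\mathcal E)\le C\,\G(\mathcal E)^c+Ce^{-N^c}$.
\end{itemize}
\end{cor}

The constants in (2) do not depend on the number of eigenvalues involved. Thus (2) covers individual gaps, the smallest and largest gaps, and the Tracy--Widom fluctuations, jointly for all bands. By (3), every property which holds with high probability for independent Gaussian spectra also holds for the unfolded spectra.

\begin{rem}\label{rem:sharp}
Property (T1) forces each limiting band to be a smooth image of the semicircle law. It therefore fails at a cusp, such as that of $G+B$ when $B$ has eigenvalues $\pm1$ in equal numbers \cite{BrH}. The norms in the definition of a phase cannot be omitted either. For $\beta=2$ and $B$ a rank one projection, $G+B$ has a semicircular limit and no outlier. Yet its largest eigenvalue is not asymptotically Tracy--Widom \cite{Pe}, so (T1) fails. Both examples have the form \eqref{model}, up to the negligible cut-off.
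\end{rem}

Sections \ref{sec:eq} and \ref{sec:transport} treat matrices of the form $A+\Gamma_t$, and Section \ref{sec:univ} proves Corollary \ref{cor:univ}. In Section \ref{sec:back} we reduce \eqref{model} to that case and prove the two theorems.

\section{Study of the limiting measures}\label{sec:eq}

For a compactly supported probability measure $\nu$ set
$$g_\nu(z):=\int\frac{d\nu(y)}{z-y},\qquad F_\nu(u,w):=\int\frac{d\nu(y)}{(u-y)^2+w},\qquad F_\nu(u):=F_\nu(u,0).$$
We recall Biane's description \cite{Bi} of $\mu_s:=\nu\boxplus\sigma_s$. Let
$$w_s(u):=\inf\{w\ge0:F_\nu(u,w)\le1/s\},\qquad \psi_s(u):=u+s\int\frac{(u-y)\,d\nu(y)}{(u-y)^2+w_s(u)}.$$
Then $\psi_s$ is an increasing homeomorphism of $\R$, and $\mu_s$ has density $\sqrt{w_s(u)}/(\pi s)$ at $\psi_s(u)$. The support of $\nu$ lies in the closure of $\{w_s>0\}=\{F_\nu>1/s\}$. For $\Im\omega>0$, the point $\omega+sg_\nu(\omega)$ is in the upper half-plane exactly when $\Im\omega>\sqrt{w_s(\Re\omega)}$. This map is a bijection from that region onto the upper half-plane, it extends to a homeomorphism of the closures with boundary values $\psi_s$, and
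\begin{equation}\label{subord}
g_{\mu_s}\big(\omega+sg_\nu(\omega)\big)=g_\nu(\omega).
\end{equation}
In particular $\partial_sg_{\mu_s}=-g_{\mu_s}g_{\mu_s}'$.

We say that $\nu$ is \emph{$t$-regular} if $F_\nu>1/t$ on $\supp\nu$, and $F_\nu'\ne0$ wherever $F_\nu=1/t$. We denote by $\Va_\eps(\nu)$ the convex set of probability measures that are supported in $\supp\nu+[-\eps,\eps]$ and lie within $1$-Wasserstein distance $\eps$ of $\nu$.

\begin{lem}\label{lem:reg}
Let $\nu^*$ be $t$-regular. Then $O:=\{F_{\nu^*}>1/t\}$ has finitely many components $O^\alpha$. There are $\eps>0$ and $s_0\in(0,t)$ such that, uniformly in $\nu\in\Va_\eps(\nu^*)$, the measures $\mu_s=\nu\boxplus\sigma_s$ have the following properties.
\begin{itemize}
\item[(i)] For $s\in[s_0,t]$, $\mu_s$ is regular. It has one band of mass $\nu(O^\alpha)\ge c$ for each $\alpha$, and the bands are at distance at least $c$ from each other. The increasing map $T_s^\alpha$ from $\sigma$ to the normalized band satisfies $(T^\alpha_s)'\ge c$. As a function of $(s,x)$ it is holomorphic and bounded in a fixed complex neighborhood of $[s_0,t]\times[-2,2]$.
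\item[(ii)] Between any two consecutive components there is a point $u$ such that $u+sg_\nu(u)$ is at distance at least $c$ from $\supp\mu_s$ for all $s\in[0,t]$. For $s\ge s_0$ it separates the two corresponding bands.
\end{itemize}
\end{lem}

\begin{proof}
The function $F_{\nu^*}$ is lower semicontinuous, and strictly convex off the support. Hence $O$ is open and each component meets the support. By compactness there are finitely many components. Since $F_{\nu^*}'\neq0$ on the level $1/t$, their closures are disjoint and $F_{\nu^*}<1/t$ outside $\overline O$.

Take first $(\nu,s)=(\nu^*,t)$. The graph of $w_t$ over $\overline{O^\alpha}$ avoids $\supp\nu\times\{0\}$. Near this graph $F_\nu(u,w)$ is analytic and $\partial_wF_\nu<0$. By the implicit function theorem, the restrictions of $w_t$ and $\psi_t$ to $O^\alpha$ extend analytically past the endpoints, where $w_t$ has simple zeros. Put $\omega=u+i\sqrt{w_t(u)}$. Differentiating $\psi_t(u)=\omega+tg_\nu(\omega)$ and using $t\int|\omega-y|^{-2}d\nu=1$, we find
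$$\psi_t'=\Big(1+\frac{(w_t')^2}{4w_t}\Big)\Re\big(1+tg_\nu'(\omega)\big)=2t\Big(w_t+\frac{(w_t')^2}4\Big)\int\frac{d\nu(y)}{|\omega-y|^4},$$
which is positive on $\overline{O^\alpha}$. So $\mu_t$ is regular. For a regular measure, the power $2/3$ of the mass counted from an edge is a local analytic coordinate. It follows that $T_t^\alpha$ is analytic near $[-2,2]$ with positive derivative.

As $\eps\to0$, $F_\nu$ converges to $F_{\nu^*}$ uniformly in a complex neighborhood of the above graphs, and so does the integral defining $\psi_s$. These applications of the implicit function theorem therefore persist, with uniform bounds, for $s$ near $t$. No new endpoint of $\{F_\nu>1/s\}$ appears. Indeed, by compactness $F_{\nu^*}(\cdot,w)>1/t$ near $\supp\nu^*$ for some $w>0$, an inequality which is stable, and elsewhere $F_\nu\to F_{\nu^*}$ in $C^1$. The mass of a band follows from \eqref{subord}, as $\oint g_{\mu_s}dz=\oint g_\nu(1+sg_\nu')\,d\omega=\oint g_\nu\,d\omega$.

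For (ii), take a fixed interval between the two components on which $tF_\nu\le1-c$. For $s\le t$ we have there $w_s=0$, $\psi_s(u)=u+sg_\nu(u)$ and $\psi_s'\ge c$. Its midpoint has the required property.
\end{proof}

\begin{lem}\label{lem:converse}
If $\mu=\nu\boxplus\sigma_t$ is regular, then $\nu$ is $t$-regular.
\end{lem}

\begin{proof}
The set $O=\{F_\nu>1/t\}$ is the preimage under $\psi_t$ of the interior of $\supp\mu$. Let $u\in\partial O$ and suppose, for instance, that $e=\psi_t(u)$ is a right edge. By regularity, $g_\mu(e+\zeta^2)$ extends to a holomorphic function of $\zeta$ near $0$, real for real $\zeta$, with nonzero derivative at $0$. Hence $\omega=e+\zeta^2-tg_\mu(e+\zeta^2)$ is a local coordinate which sends $0$ to $u$ and preserves the real axis. By \eqref{subord}, $g_\nu$ extends from the upper half-plane to a holomorphic function near $u$ which is real on the real axis. Thus $u\notin\supp\nu$. Moreover $\omega+tg_\nu(\omega)=e+\zeta^2$ has a nonzero second derivative at $u$, that is, $F_\nu'(u)\ne0$. Since $\supp\nu\subset\overline O$, we get $\supp\nu\subset O$. Outside $\overline O$, strict convexity gives $F_\nu<1/t$.
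\end{proof}

\section{Construction of exact transport maps}\label{sec:transport}

In this section we prove the following result.

\begin{thm}\label{thm:deformed}
Let $\nu_1^*,\dots,\nu_d^*$ be $t$-regular, and let $\eps$ be given by Lemma \ref{lem:reg}. Let $A\in\Ha_N^d$ be deterministic or random, independent of $\Gamma$, and such that:
\begin{itemize}
\item[(a)] almost surely $\mu_{A_k}\in\Va_\eps(\nu_k^*)$, and the number $n_\alpha$ of eigenvalues of $A_k$ in each component $O^\alpha$ is not random;
\item[(b)] $\|f(A)-\E f(A)\|_{L^p}\le C\sqrt p$ for all $p\ge1$ and all $f$ that are $1$-Lipschitz for $|\cdot|$.
\end{itemize}
Let $\PP$ be a probability measure on $\{\|X\|\le C\}$ with density at most $e^{CN^2}$ with respect to the law of $G$. Assume that $\PP$ is within total variation distance $Ce^{-cN}$ of the law of $A+\Gamma_t$. Then the eigenvalue laws of all such $\PP$ form a smoothly Gaussian family.
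\end{thm}

The value of $\eps$ may depend on $k$.

\subsection{The unfolded dynamics}
From now on $\alpha$ runs over the bands of all $d$ matrices. Apply Lemma \ref{lem:reg} to $\mu^k_s:=(\E\mu_{A_k})\boxplus\sigma_s$. Extend the maps $T_s^\alpha$ from a neighborhood of $[-2,2]$ to diffeomorphisms of $\R$ that are affine near $\pm\infty$, with uniform bounds. The maps $T_0^\alpha$ of Definition \ref{def:sg} will be these maps at the final time $s=t$.

The eigenvalues of each matrix of $A+\Gamma_s$ do not collide for $s>0$, and they follow Dyson Brownian motion \cite[Section 4.3]{AGZ}:
\begin{equation}\label{dbm}
d\lambda_i=\sqrt{\frac2{\beta N}}\,db_i+\frac1N\sum_{j\ne i}\frac{ds}{\lambda_i-\lambda_j}.
\end{equation}
Cut their labels into blocks of sizes $n_\alpha$ and set $x_i^\alpha(s):=(T_s^\alpha)^{-1}(\lambda_i^\alpha(s))$ for $s\in[s_0,t]$. Let $\gamma_i^\alpha\in[-2,2]$ be the $i/n_\alpha$-quantile of $\sigma$. For a configuration $x$ define
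$$\Ma^\alpha:=\sum_i\delta_{x_i^\alpha}-n_\alpha\sigma,\qquad \|\Ma\|_*:=\max_\alpha\sup_{\|f\|_{C^{20}}\le1}|\Ma^\alpha(f)|.$$
For a small $\kappa\in(0,1/4)$ and $\Lambda\ge1$, let
$$\mathcal K:=\{x:\ x_1^\alpha<\dots<x^\alpha_{n_\alpha},\ |x_i^\alpha-\gamma_i^\alpha|<N^{-\kappa}\ \ \forall\,i,\alpha\},\qquad \Oa_\Lambda:=\{x\in\mathcal K:\|\Ma\|_*<\Lambda\}.$$
The set $\mathcal K$ is convex. We only need the following coarse estimate, proved in Section \ref{sec:app}.

\begin{lem}\label{lem:apriori}
If $\kappa$ is small, there is an integer $\Lambda_*\ge N^c$ such that, for $1\le\Lambda\le\Lambda_*$, the process $x(s)$ stays in $\Oa_\Lambda$ during $[s_0,t]$ with probability at least $1-Ce^{-c\Lambda^2}$. Also $\G(\Oa_\Lambda)\ge1-Ce^{-c\Lambda^2}$.
\end{lem}

Let $\rho$ be the density with respect to $\G$ of the unfolded eigenvalues under $\PP$. On bounded sets, $|\lambda_i-\lambda_j|\le C|x_i-x_j|$ within a band and $|\lambda_i-\lambda_j|\le C$ otherwise. The normalizing constants of the Gaussian ensembles are $e^{O(N^2)}$. Weyl's integration formula therefore gives
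\begin{equation}\label{crude}
\rho\le e^{N^3}.
\end{equation}
The same bound holds on $\mathcal K$ for the density of $x(s_0)$.

We now compute the generator of $x(s)$. Omit the index $s$ and put $\theta_\alpha:=n_\alpha/N$,
$$\mathsf a^\alpha(x):=\frac{\theta_\alpha}{(T^\alpha)'(x)^2},\qquad
\mathsf k^{\alpha\alpha}(x,y):=\frac1{T^\alpha(x)-T^\alpha(y)}-\frac1{(T^\alpha)'(x)(x-y)}.$$
Let $\mathsf k^{\alpha\alpha'}(x,y):=1/(T^\alpha(x)-T^{\alpha'}(y))$ for distinct bands of one matrix, and $\mathsf k^{\alpha\alpha'}:=0$ for bands of different matrices. These functions are analytic for $x,y$ near $[-2,2]$. The imaginary part of $\partial_sg=-gg'$ says that the quantiles of $\mu_s^k$ move with velocity $\Re g_{\mu^k_s}$. As $\Re g_\sigma(x)=x/2$ on $(-2,2)$, this reads
$$\partial_sT^\alpha(x)=\frac{\theta_\alpha\,x}{2(T^\alpha)'(x)}+\sum_{\alpha'}\theta_{\alpha'}\int \mathsf k^{\alpha\alpha'}(x,y)\,d\sigma(y).$$
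By analyticity the identity holds in a neighborhood of $[-2,2]$. We insert it in It\^o's formula for $(T_s^\alpha)^{-1}(\lambda_i^\alpha)$. On $\mathcal K$, dropping $\alpha$, we obtain
\begin{multline}\label{sde}
dx_i=\sqrt{\frac{2\mathsf a(x_i)}{\beta n}}\,db_i+\mathsf a(x_i)\Big[\frac1n\sum_{j\ne i}\frac1{x_i-x_j}-\frac{x_i}2\Big]ds+\frac{\mathsf a'(x_i)}{\beta n}\,ds\\
+\frac1N\Big[\mathsf b(x_i)+\sum_{\alpha'}\int\mathsf c^{\alpha\alpha'}(x_i,y)\,d\Ma^{\alpha'}(y)\Big]ds,
\end{multline}
where
$$\mathsf c^{\alpha\alpha'}(x,y):=\frac{\mathsf k^{\alpha\alpha'}(x,y)}{T'(x)},\qquad
\mathsf b(x):=-\mathsf c^{\alpha\alpha}(x,x)-\frac{T''(x)}{\beta T'(x)^3}-\frac{\mathsf a'(x)}{\beta\theta}.$$
Modify the coefficients away from $[-2,2]$ so that $\mathsf a-1$, $\mathsf b$ and $\mathsf c$ are smooth and compactly supported and $\mathsf a\ge c$, with uniform bounds on all derivatives.

Next we lift \eqref{sde} to the matrix space $E:=\prod_\alpha\Ha_{n_\alpha}$. Functions of $x$ are identified with functions on $E$ that are invariant under conjugation of each component. Then $\G$ corresponds to the standard Gaussian measure on $E$. We write $\|\cdot\|_p$ for the $L^p$ norms of this measure and $\nabla^*$ for the adjoint of $\nabla$ in its $L^2$ space. At a diagonal matrix, the gradient of an invariant function $f$ is diagonal with entries $\frac2{\beta n_\alpha}\partial_{x_i^\alpha}f$. For $Z,Y\in E$ set
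\begin{align*}
(\mathcal A(Z)Y)^\alpha&:=\tfrac12\big(\mathsf a^\alpha(Z^\alpha)Y^\alpha+Y^\alpha\mathsf a^\alpha(Z^\alpha)\big),\\
\mathcal B(Z)^\alpha&:=\frac1N\Big[\mathsf b^\alpha(Z^\alpha)+\sum_{\alpha'}\int\mathsf c^{\alpha\alpha'}(Z^\alpha,y)\,d\Ma^{\alpha'}(y)\Big].
\end{align*}
Then $c\le\mathcal A\le C$, and $|\mathcal B|\le C\Lambda$ on $\Oa_\Lambda$. The first line of \eqref{sde} is the diffusion with Dirichlet form $\sum_{\alpha,i}\frac1{\beta n_\alpha}\int\mathsf a^\alpha(x_i^\alpha)(\partial_{x_i^\alpha}f)^2d\G=\frac12\int\langle\mathcal A\nabla f,\nabla f\rangle\,d\G$. So the generator of \eqref{sde} is the restriction to invariant functions of
\begin{equation}\label{gen}
f\mapsto-\tfrac12\nabla^*(\mathcal A\nabla f)+\langle\mathcal B,\nabla f\rangle.
\end{equation}

\subsection{An $L^2$ bound on the density}
We first show that, on $\Oa_\Lambda$, the logarithmic Sobolev constant of $\G$ can be made small at a polynomial cost.

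\begin{lem}\label{lem:lsi}
Let $2\le K\le N^c$ and $f\in H^1_0(\Oa_\Lambda)$ with $\|f\|_2=1$. Then
$$\int f^2\log f^2\,d\G\le\frac CK\|\nabla f\|_2^2+K^C\Lambda^2.$$
\end{lem}

\begin{proof}
Let $\ell:=K^{-2}$ and subdivide $[-2,2]$ by equally spaced points $y_l$, with spacing in $[\ell/2,\ell]$. Fix a smooth $\psi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi_l:=\psi((\cdot-y_l)/\ell)$, let $\Psi_l(y):=\int_{-\infty}^y\psi_l$, and set
$$Q(x):=\ell^{-2}\sum_{\alpha,l}\Ma^\alpha(\Psi_l)^2.$$
Write $d\G=e^{-\mathsf H}dx$. We claim that $\Hess(\mathsf H+Q)(v,v)\ge cK|v|^2$ on $\mathcal K$, where $|v|^2=\sum_\alpha\frac{\beta n_\alpha}2\sum_i(v_i^\alpha)^2$. It suffices to treat one band. For each $l$,
$$\Big(\sum_i\psi_l(x_i)\Big)\sum_i\psi_l(x_i)v_i^2=\sum_{i<j}\psi_l(x_i)\psi_l(x_j)(v_i-v_j)^2+\Big(\sum_i\psi_l(x_i)v_i\Big)^2.$$
Since $\ell\gg N^{-\kappa}$, on $\mathcal K$ we have $\sum_i\psi_l(x_i)\ge cn\ell^{3/2}$ and $\sum_l\psi_l(x_i)\ge1$. Also $\sum_l\psi_l(x_i)\psi_l(x_j)\le C\ell^2(x_i-x_j)^{-2}$. Summing over $l$ and dividing by $\ell^2$ gives
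$$cK|v|^2\le\beta\sum_{i<j}\frac{(v_i-v_j)^2}{(x_i-x_j)^2}+2\ell^{-2}\sum_l\Big(\sum_i\psi_l(x_i)v_i\Big)^2.$$
The first term is at most $\Hess\mathsf H(v,v)$. The second equals $\Hess Q(v,v)$ up to the term $2\ell^{-2}\sum_l\Ma(\Psi_l)\sum_i\psi_l'(x_i)v_i^2$. On $\mathcal K$ we have $|\Ma(\Psi_l)|\le CN^{1-\kappa}$, so this term is at most $K^CN^{-\kappa}|v|^2$ in absolute value. The claim follows for $K\le N^c$.

By the Bakry--\'Emery criterion \cite{BGL}, the probability measure $z^{-1}e^{-Q}1_{\mathcal K}\,\G$ satisfies a logarithmic Sobolev inequality with constant $C/K$. Applied to $z^{1/2}e^{Q/2}f$, it gives
$$\int f^2(\log f^2+Q+\log z)\,d\G\le\frac CK\int\big|\nabla f+\tfrac12f\nabla Q\big|^2d\G.$$
On $\Oa_\Lambda$ we have $Q+|\nabla Q|^2\le K^C\Lambda^2$. Using this also with a fixed $\Lambda_0$ such that $\G(\Oa_{\Lambda_0})\ge1/2$, we get $-\log z\le K^C$. As $Q\geq0$, the lemma follows.
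\end{proof}

Let $s_1:=(s_0+t)/2$. For $s\in[s_0,s_1]$, let $h_s$ be the density with respect to $\G$ of $x(s)$, restricted to the event that the process has stayed in $\Oa_\Lambda$ since time $s_0$.

\begin{lem}\label{lem:L2}
We have $\|h_{s_1}\|_2\le e^{C\Lambda^2}$.
\end{lem}

\begin{proof}
By monotone convergence we may replace $\Oa_\Lambda$ by a smooth relatively compact open subset. Then $h_s$ solves the Fokker--Planck equation of \eqref{gen} with Dirichlet boundary conditions, and
$$\frac d{ds}\|h_s\|_2^2=-\int\langle\mathcal A\nabla h_s,\nabla h_s\rangle\,d\G+2\int h_s\langle\mathcal B,\nabla h_s\rangle\,d\G\le-c\|\nabla h_s\|_2^2+C\Lambda^2\|h_s\|_2^2.$$
Let $f:=h_s/\|h_s\|_2$. Since $\|h_s\|_1\le1$, Jensen's inequality gives $\int f^2\log f^2\,d\G\ge-2\log\|f\|_1\ge\log\|h_s\|_2^2$. By Lemma \ref{lem:lsi}, $y:=\Lambda^{-2}\log\|h_s\|_2^2$ therefore satisfies
$$y'\le-cK(y-K^{C_1})\qquad\forall\,K\in[2,N^c].$$
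When $y\ge2^{C_1+1}$ we take $K=\min\{N^c,(y/2)^{1/C_1}\}$, so that $y'\le-cy\min\{N^c,y^{1/C_1}\}$. By \eqref{crude}, $y(s_0)\le2N^3$. Hence $y$ falls below a level $y_1\ge2^{C_1+1}$ within time $C(N^{-c}\log N+y_1^{-1/C_1})$, and then stays below it. For $y_1$ a large constant this time is less than $s_1-s_0$.
\end{proof}

\subsection{Dimension-free regularity}
On $[s_1,t]$ we truncate the drift instead of killing the process. With a suitable normalization of the Fourier transform,
$$\int\mathsf c^{\alpha\alpha'}(Z^\alpha,y)\,d\Ma^{\alpha'}(y)=\iint\hat{\mathsf c}^{\alpha\alpha'}(\zeta',\zeta)\,e^{i\zeta'Z^\alpha}\,\Ma^{\alpha'}(e^{i\zeta\cdot})\,d\zeta'd\zeta,$$
where $\hat{\mathsf c}$ decays faster than any power. Let $\chi_L(w):=w\,\psi(|w|/L)$. Define $\mathcal B^\Lambda$ like $\mathcal B$, but with $\Ma^{\alpha'}(e^{i\zeta\cdot})$ replaced by $\chi_L(\Ma^{\alpha'}(e^{i\zeta\cdot}))$, where $L=C\Lambda(1+|\zeta|)^{20}$. Then $\mathcal B^\Lambda$ is equivariant and equals $\mathcal B$ on $\Oa_\Lambda$.

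Below, $\partial_I$ denotes the derivative along an ordered $j$-tuple $I$ of vectors of an orthonormal basis of $E$, and $|\nabla^jf|^2:=\sum_I|\partial_If|^2$. The point of the next lemma is that its constants do not depend on $N$.

\begin{lem}\label{lem:coef}
For all $j\ge0$ and $Z,Y\in E$,
$$\sum_{|I|=j}|(\partial_I\mathcal A)(Z)Y|^2\le C_j|Y|^2,\qquad |\nabla^j\mathcal B^\Lambda(Z)|\le C_j\Lambda.$$
\end{lem}

\begin{proof}
Let $G_1,\dots,G_j$ be independent standard Gaussian vectors in $E$, and let $\DD^j$ denote the $j$-th differential. Then $|\nabla^jf|^2=\E|\DD^jf[G_1,\dots,G_j]|^2$. By Duhamel's formula,
$$\|\DD^je^{i\zeta Z^\alpha}[G_1,\dots,G_j]\|\le|\zeta|^j\|G_1\|\cdots\|G_j\|,$$
and $\E\|G_1\|^2\le C$. The first bound follows by Fourier inversion, since left and right multiplication by a matrix $Y'$ have norm at most $\|Y'\|$ for $|\cdot|$.

Since $|Y'|\le CN\|Y'\|$, we also get $|\nabla^j(N^{-1}e^{i\zeta Z^\alpha})|\le C_j|\zeta|^j$. The gradient of $\Ma^\alpha(e^{i\zeta\cdot})$ is $\frac{2i\zeta}{\beta n_\alpha}e^{i\zeta Z^\alpha}$, so $|\nabla^j\Ma^\alpha(e^{i\zeta\cdot})|\le C_j|\zeta|^j$ for $j\ge1$. Finally $|\chi_L|\le2L$, and the derivatives of $\chi_L$ are bounded uniformly in $L\ge1$. The Hilbert--Schmidt norm is multiplicative on tensor products, so the chain and product rules give the second bound.
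\end{proof}

For $s\in[s_1,t]$, let $h_s$ be the density of the diffusion on $E$ with generator \eqref{gen}, with $\mathcal B^\Lambda$ in place of $\mathcal B$, started from $h_{s_1}$. It is an invariant function. We write $h^\Lambda:=h_t$. Until they leave $\Oa_\Lambda$, the eigenvalues of this diffusion solve the martingale problem of \eqref{sde}, whose coefficients are smooth there. So both $h^\Lambda\G$ and the law of $x(t)$ dominate the law of $x(t)$ restricted to the event of Lemma \ref{lem:apriori}. Consequently
\begin{equation}\label{L1}
\|h^\Lambda-\rho\|_1\le Ce^{-c\Lambda^2}\qquad\forall\,\Lambda\in[1,\Lambda_*].
\end{equation}

\begin{lem}\label{lem:smooth}
For all $m\geq0$ we have $\|\nabla^mh^\Lambda\|_2\le C_me^{C\Lambda^2}$, where $C$ does not depend on $m$.
\end{lem}

\begin{proof}
The equation is $\partial_sh=-\nabla^*J$, with $J:=\frac12\mathcal A\nabla h-\mathcal B^\Lambda h$. In orthonormal coordinates, $\partial_i\nabla^*J=\nabla^*\partial_iJ+J_i$. Iterating this identity and using the symmetry of $\nabla^mh$, we find that $e_m:=\|\nabla^mh_s\|_2^2$ satisfies
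$$\tfrac12e_m'=-\int\langle\nabla^{m+1}h,\nabla^mJ\rangle\,d\G-m\int\langle\nabla^mh,\nabla^{m-1}J\rangle\,d\G.$$
The product rule and Lemma \ref{lem:coef} give, pointwise,
$$\big|\nabla^mJ-\tfrac12\mathcal A\nabla^{m+1}h\big|+m|\nabla^{m-1}J|\le C_m\Lambda\sum_{j\le m}|\nabla^jh|,$$
where $\mathcal A$ acts on one index. Therefore
\begin{equation}\label{energy}
e_m'\le-c\,e_{m+1}+C_m\Lambda^2\sum_{j\le m}e_j.
\end{equation}
For $m=0$, Gronwall's lemma and Lemma \ref{lem:L2} bound $\sup e_0+\int_{s_1}^te_1\,ds$ by $e^{C\Lambda^2}$. For $m\ge1$, multiply \eqref{energy} by $(s-s_1)^m$ and integrate. By induction,
$$\sup_s\,(s-s_1)^me_m+\int_{s_1}^t(s-s_1)^me_{m+1}\,ds\le C_m\Lambda^{2m}e^{C\Lambda^2},$$
which proves the bound.

To justify the computation, project the equation onto polynomials of bounded degree. The projection commutes with $(\nabla^m)^*\nabla^m$, so the same estimates hold for these Galerkin approximations. They pass to a weak limit as the degree tends to infinity. For fixed $N$ the coefficients of the diffusion have bounded derivatives of all orders, and testing against the backward Kolmogorov equation identifies the limit with $h_s$.
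\end{proof}

\begin{proof}[Proof of (T2)]
By \eqref{L1} and Lemma \ref{lem:smooth}, $h^{\Lambda+1}-h^\Lambda$ has $L^1$ norm at most $Ce^{-c\Lambda^2}$ and $L^2$ norm at most $e^{C\Lambda^2}$. For $q>1$ close to $1$, H\"older's inequality and summation over integers give
$$\|h^{\Lambda_*}\|_q\le C,\qquad\|h^{\Lambda_*}-h^\Lambda\|_q\le Ce^{-c\Lambda^2}.$$
The orthogonal projection $\Pi_K$ onto polynomials of degree at most $K$ on $E$ sends invariant functions into $\mathcal P_K$. The operator $(\nabla^m)^*\nabla^m$ acts on Hermite polynomials of degree $l$ as multiplication by $l(l-1)\cdots(l-m+1)$. Hence
$$\|h^\Lambda-\Pi_Kh^\Lambda\|_2\le C_mK^{-m/2}e^{C\Lambda^2}.$$
Given $D$ and $K\geq2$, take $\Lambda=\min\{\Lambda_*,\lceil(c^{-1}D\log K)^{1/2}\rceil\}$ and then $m$ large in terms of $D$. This gives $\|h^{\Lambda_*}-\Pi_Kh^\Lambda\|_q\le C_DK^{-D}$. Finally set $h:=\min\{\rho,h^{\Lambda_*}\}$ and $\tilde h:=\rho-h$. By \eqref{L1}, $\|\tilde h\|_1\le Ce^{-N^c}$. After decreasing $q$, interpolation also gives $\|h-h^{\Lambda_*}\|_q\le Ce^{-N^c}$.
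\end{proof}

\subsection{The transport map as a flow}
We now deduce (T1) from (T2). In this subsection a subscript $r\in[0,1)$ denotes Ornstein--Uhlenbeck smoothing,
$$f_r(Z):=\E f\big(rZ+\sqrt{1-r^2}\,G\big).$$
It preserves $\mathcal P_K$, it satisfies $r\partial_rf_r=\nabla^*\nabla f_r$, and
\begin{equation}\label{mehler}
r^{-1}\nabla f_r(Z)=(1-r^2)^{-1/2}\,\E\big[G\,f\big(rZ+\sqrt{1-r^2}\,G\big)\big].
\end{equation}
Testing \eqref{mehler} against unit vectors and using H\"older's inequality, we get
\begin{equation}\label{length}
\int_0^1\|\nabla f_r\|_1\frac{dr}r\le C\sqrt{p'}\,\|f\|_p,\qquad p>1,\quad p':=\frac p{p-1}.
\end{equation}

Following \cite{KM}, consider the equation
$$\dot Z_r=\frac{\nabla\rho_r}{r\rho_r}(Z_r),\qquad Z_0=G.$$
The field is smooth for $r\in[0,1)$, and the measures $\rho_r\G$ solve its continuity equation. By \eqref{length} it is integrable against these measures. Hence almost every trajectory is defined on $[0,1)$ and $Z_r$ has density $\rho_r$ \cite[Proposition 8.1.8]{AGS}. The trajectories have finite length, so $Z_1:=\lim_{r\to1}Z_r$ exists and has density $\rho$. Being equivariant, the flow preserves diagonal matrices and the order of their entries. It thus induces a flow $x(r)$ of ordered eigenvalues, and $x=x(0)\mapsto x(1)$ transports $\G$ exactly onto $\rho\,\G$. It remains to write $x_i^\alpha(1)=x_i^\alpha+\varphi_x^\alpha(x_i^\alpha)/N$ with the bound \eqref{tail}.

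\smallskip
\emph{Step 1: lengths.} Set
$$L(f):=\int_0^1\frac{|\nabla f_r|}{r\rho_r}(Z_r)\,dr.$$
By \eqref{length}, $\E L(f)\le C\sqrt{p'}\|f\|_p$. Taking $p=1+N^{-3}$ and using \eqref{crude}, we obtain $\E L(\tilde h)\le Ce^{-N^c}$.

We claim that all moments of $L(h)$ are bounded. Let $\mathcal R:=((h^q)_r)^{1/q}/h_r\ge1$. For a unit vector $v$, and with $h$ evaluated at $rZ+\sqrt{1-r^2}\,G$, the inequalities of Jensen and H\"older give
$$\frac{\E[\langle G,v\rangle h]}{\E h}\le\log\frac{\E[e^{\langle G,v\rangle}h]}{\E h}\le\log\mathcal R+\frac{q'}2.$$
Since $h_r\le\rho_r$, it follows from \eqref{mehler} that for $D\ge1$
$$(1-r^2)^{D/2}\int\Big(\frac{|\nabla h_r|}{r\rho_r}\Big)^D\rho_r\,d\G\le C_D\int\mathcal R\,h_r\,d\G\le C_D\|h\|_q.$$
Minkowski's inequality proves the claim.

Each eigenvalue moves by at most $CN^{-1/2}L(\rho)$. So, outside an event of probability $O(N^{-D})$ for every $D$,
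\begin{equation}\label{rigidflow}
|x_i^\alpha(r)-\gamma_i^\alpha|\le2N^{-\kappa}\qquad\forall\,i,\alpha,r.
\end{equation}

\emph{Step 2: gradients of symmetric polynomials.} Let $p\in\mathcal P_K$ with $K\le N^c$. It is a polynomial in the power sums of order at most $K$. At a given $x$, the diagonal entries of $\nabla p$ are therefore $N^{-1}\pi^\alpha(x_i^\alpha)$, where $\pi^\alpha$ is a polynomial of degree less than $K$ which does not depend on $i$. It is unique, hence linear in $p$. If $x$ satisfies \eqref{rigidflow}, then
\begin{equation}\label{markov}
\|\pi^\alpha\|_{C^m(I_N)}\le C_mK^{2m+2}|\nabla p|(x),\qquad I_N:=[-2-2N^{-\kappa},2+2N^{-\kappa}].
\end{equation}
Indeed, Markov's polynomial inequality gives $\|\pi'\|_\infty\le K^2\|\pi\|_\infty$ on $I_N$. So $|\pi|\ge\frac12\|\pi\|_\infty$ on a subinterval of length $K^{-2}/2$, which contains at least $cNK^{-3}$ of the points. As $|\nabla p|^2\ge cN^{-1}\sum_i\pi(x_i)^2$, this bounds $\|\pi\|_\infty$. Applying Markov's inequality $m$ more times gives \eqref{markov}.

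\smallskip
\emph{Step 3: the smooth part of the velocity.} Choose $J$ with $N^c/2<2^J\le N^c$, for $c$ as in Step 2. By (T2) there are $p_j\in\mathcal P_{2^j}$, $0\le j\le J$, with $\|h-p_j\|_q\le C_D2^{-jD}$ for all $D$. Let $\pi_r^\alpha$ be the polynomials attached to $(p_J)_r$ at $x(r)$. Fix a linear extension operator from $I_N$ to $\R$ which is bounded on every $C^m$, uniformly in $N$ \cite[Chapter VI]{St}. Let $v_r^\alpha$ be the extension of $\pi_r^\alpha/(r\rho_r(Z_r))$ if \eqref{rigidflow} holds, and $v_r^\alpha:=0$ otherwise. Set
$$\Theta_m:=\max_\alpha\int_0^1\|v_r^\alpha\|_{C^m}\,dr.$$
For any $j\le J$, write $p_J=p_j+\sum_{l=j+1}^J(p_l-p_{l-1})$ and apply \eqref{markov} to each term:
$$\Theta_m\le C_m\Big[2^{j(2m+2)}L(h)+2^{j(2m+2)}L(h-p_j)+\sum_{l=j+1}^J2^{l(2m+2)}L(p_l-p_{l-1})\Big].$$
The last two terms have expectation at most $C_{m,D}2^{-jD}$. Also $L(h)\le2^j$ outside an event of probability $C_D2^{-jD}$. So $\Theta_m\le C_m2^{j(2m+3)}$ outside an event of probability $C_{m,D}2^{-jD}$. Given $u\in[1,N]$, we take $2^j$ comparable to a small power of $u$. Since $D$ is arbitrary,
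\begin{equation}\label{theta}
\G(\Theta_m>u)\le C_{m,D}u^{-D}\qquad\forall\,u\in[1,N].
\end{equation}

\emph{Step 4: conclusion.} Let $\Phi^\alpha$ be the time-one flow on $\R$ of the field $v_r^\alpha/N$, and let $\eps_i^\alpha:=x_i^\alpha(1)-\Phi^\alpha(x_i^\alpha)$. Suppose that \eqref{rigidflow} holds and that $\Theta_m\le N$, where $m\ge1$. Then Gronwall's lemma gives
$$\|\Phi^\alpha-{\rm Id}\|_{C^m}\le C_m\frac{\Theta_m}N,\qquad|\eps_i^\alpha|\le C\,L(\rho-p_J).$$
Moreover $\E L(\rho-p_J)\le C_DN^{-D}$ for every $D$. Let $\delta_x$ be the smallest gap of $x$ within a band, and define
$$\varphi_x^\alpha(y):=N\big(\Phi^\alpha(y)-y\big)+N\sum_i\eps_i^\alpha\,\psi\Big(\frac{4(y-x_i^\alpha)}{\delta_x}\Big).$$
Then $x_i^\alpha(1)=x_i^\alpha+\varphi_x^\alpha(x_i^\alpha)/N$ for almost every $x$. Integration by parts under $\G_n$ along $\sum_{j>i}\partial_{x_j}$ gives
$$\E\sum_{l\le i<j}\frac1{x_j-x_l}=\frac n2\,\E\sum_{j>i}x_j\le Cn^2,$$
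so $\E\delta_x^{-1}\le CN^3$. Hence the second term of $\varphi_x^\alpha$ has $C^m$ norm at most $1$ outside an event of probability $C_{m,D}N^{-D}$. Together with \eqref{theta}, this proves \eqref{tail} and Theorem \ref{thm:deformed}.\qed

\section{Universality results}\label{sec:univ}

\begin{proof}[Proof of Corollary \ref{cor:univ}]
Use the coupling $\hat\lambda_i^\alpha=x_i^\alpha+\varphi_x^\alpha(x_i^\alpha)/N$ and let $\Theta:=\max_\alpha\|\varphi_x^\alpha\|_{C^1}$. Both quantities in (1) are at most $\Theta/N$, so (1) is \eqref{tail} with $u=N^\theta$. When $\Theta\le N/2$, the logarithms in (2) differ by at most $2\Theta/N$. The two differences in (2) are therefore bounded by $CN^{-1}\E\min\{\Theta,N\}$ and $CN^{-1/3}\E\min\{\Theta,N\}$, and this expectation is bounded by \eqref{tail}. Finally, (T2) gives $P(\hat\lambda\in\mathcal E)\le\|h\|_q\,\G(\mathcal E)^{1-1/q}+\|\tilde h\|_1$.
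\end{proof}

\section{Matrix models under the backward heat flow}\label{sec:back}

Let $\Omega_\delta$ be the open $\delta$-neighborhood of $\Omega$, for $\|\cdot\|$, in the complexification of $\Ha_N^d$. The $k$-th component of $\nabla H$ is $W_k'(X_k)$ plus a series of cyclic derivatives multiplied by normalized traces, symmetrized if $\beta=1$. We define $W_k'(X_k)$ on $\Omega_\delta$ by Cauchy's formula. By Hypothesis \ref{hypo}, for some $\delta>0$ the map $\nabla H$ is holomorphic on $\Omega_\delta$ and satisfies $\|\nabla H\|\le C_0$ there, uniformly in $N$.

\subsection{Solving the heat equation backward}
Let $\sum_js^jH_j$ be the formal solution of $\partial_sH=\frac12(\Delta H-|\nabla H|^2)$ with $H_0=H$. This is the equation for which $e^{-H}$ solves the heat equation. The gradients $\xi_j:=\nabla H_j$ are holomorphic on $\Omega_\delta$, and $\xi(s,\cdot):=\sum_js^j\xi_j$ formally solves
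\begin{equation}\label{burgers}
\partial_s\xi=\tfrac12\Delta\xi-\DD\xi[\xi].
\end{equation}

\begin{lem}\label{lem:series}
For $2j\le N$ we have $\|\xi_j\|\le C^{j+1}$ on $\Omega_{\delta/2}$.
\end{lem}

\begin{proof}
Fix $X\in\Omega_{\delta/2}$. For $u\in[0,1]$ define formal series in a variable $\zeta$ by
$$Z_u=X+\zeta\,\Gamma_u-\zeta^2\int_0^uY_{u'}\,du',\qquad Y_u=\xi\big(\zeta^2(1-u),Z_u\big),$$
where $\xi$ is expanded in its Taylor series at $X$. The coefficients $Z_u^{(m)}$ and $Y_u^{(m)}$ of $\zeta^m$ are determined recursively and have moments of all orders. By It\^o's formula and \eqref{burgers}, each $Y^{(m)}$ is a martingale. So $Y^{(0)}=\xi_0(X)$ and, for $m\ge1$, $Y_u^{(m)}$ is a conditional expectation of
$$Y_1^{(m)}=\sum_{l\ge1}\ \sum_{\substack{m_1+\dots+m_l=m\\ m_i\ge1}}\frac1{l!}\DD^l\xi_0(X)\big[Z_1^{(m_1)},\dots,Z_1^{(m_l)}\big].$$
By Cauchy's estimate and polarization, the multilinear map $\frac1{l!}\DD^l\xi_0(X)$ has norm at most $C_0(2e/\delta)^l$ with respect to $\|\cdot\|$.

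For $1\le m\le N$, let $z_m$ and $y_m$ be the suprema over $u$ of the $L^{N/m}$ norms of $\|Z_u^{(m)}\|$ and $\|Y_u^{(m)}\|$. Put $y_0:=C_0$. Gaussian concentration of $\|\Gamma_1\|$ gives $z_1\le C$, and clearly $z_m\le y_{m-2}$ for $m\ge2$. By H\"older's inequality,
$$y_m\le C_0\sum_{l\ge1}(2e/\delta)^l\sum_{m_1+\dots+m_l=m}z_{m_1}\cdots z_{m_l}.$$
By induction, $z_m$ and $y_m$ are bounded by the Taylor coefficients of the solution of
$$\bar z=C\zeta+\zeta^2\bar y,\qquad \bar y=\frac{C_0}{1-2e\bar z/\delta}.$$
This solution is analytic near $\zeta=0$ and independent of $N$. Hence $y_m\le C^{m+1}$, and we conclude because $Y_0^{(2j)}=\xi_j(X)$.
\end{proof}

Set $\widetilde H_s:=\sum_{2j\le N}(-s)^jH_j$. For $s\le t_0$, with $t_0$ a small constant,
\begin{equation}\label{approx}
\|\nabla\widetilde H_s-\nabla H\|\le Cs\ \text{ on }\Omega_{\delta/2},\qquad
\big|\partial_s\widetilde H_s+\tfrac12\Delta\widetilde H_s-\tfrac12|\nabla\widetilde H_s|^2\big|\le e^{-N}\ \text{ on }\Omega.
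\end{equation}
Indeed, in the second expression all powers of $s$ below $\lfloor N/2\rfloor$ cancel. By Lemma \ref{lem:series} and Cauchy's estimate, what remains is at most $N^C(Cs)^{\lfloor N/2\rfloor}$.

Fix $t\le t_0$. Let $X$ have law $\PP^N$, and solve
\begin{equation}\label{reverse}
dY_s=d\Gamma_s-\nabla\widetilde H_s(Y_s)\,ds,\qquad Y_0=X,
\end{equation}
until $Y$ leaves $\Omega$. Let $\mathcal S$ be the event that it does not leave before time $t$, and on $\mathcal S$ put $A:=Y_t$. On $\mathcal S$, the Girsanov density of $Y$ with respect to Brownian motion is
$$\exp\Big(-\int_0^t\langle\nabla\widetilde H_s,dY_s\rangle-\frac12\int_0^t|\nabla\widetilde H_s|^2ds\Big)=\exp\big(H(Y_0)-\widetilde H_t(Y_t)+O(e^{-N})\big),$$
by It\^o's formula and \eqref{approx}. Brownian motion is reversible for Lebesgue measure. Hence, uniformly in $f\ge0$,
\begin{equation}\label{reversal}
\E\big[1_{\mathcal S}f(A,X)\big]=\frac{1+O(e^{-N})}{Z_N}\int_\Omega e^{-\widetilde H_t(A)}\,\E\big[f(A,A+\Gamma_t)\,1_{\{A+\Gamma_s\in\Omega\ \forall s\le t\}}\big]\,dA.
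\end{equation}
Let $\Omega':=\{\|A\|\le M-3\sqrt t\}$. The drift in \eqref{reverse} is bounded, and $\sup_{s\le t}\|\Gamma_s\|<3\sqrt t$ with probability at least $1-e^{-cN}$. We deduce two facts.
\begin{itemize}
\item[(R1)] Given $X$ with $\|X\|\le M-6\sqrt t-Ct$, the event $\mathcal S\cap\{A\in\Omega'\}$ has probability at least $1-e^{-cN}$.
\item[(R2)] Given $\mathcal S$ and the value of $A\in\Omega'$, the law $\PP_A^N$ of $X$ is within total variation distance $Ce^{-cN}$ of the law of $A+\Gamma_t$, and is at most twice that law.
\end{itemize}

\subsection{Convex potentials: proof of Theorem \ref{thm:convex}}

\begin{lem}\label{lem:caff}
Let $H^0$ be as in Theorem \ref{thm:convex}, and let $C_2:=\sqrt{2/c_0}$. There is $\eta\in(0,c_0/2)$ with the following property. Let $0<M'\le M$, and let $H^1$ be smooth with $\|\nabla H^1\|\le\eta$ and $-\eta\le\Hess H^1\le\eta$ on $\Omega$. Under the probability measure proportional to $e^{-H^0-H^1}1_{\{\|X\|\le M'\}}dX$, the ordered eigenvalues of each $X_k$ satisfy
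$$0\le\E\lambda_j-\E\lambda_i\le C_2\,\E_{\G_N}(x_j-x_i)\qquad\forall\,i<j.$$
\end{lem}

\begin{proof}
Average the measure under simultaneous conjugation by $SO(N)$ or $SU(N)$. This does not change the eigenvalues, and it replaces $H^1$ by
$$\bar H^1(X):=-\log\int e^{-H^1(UXU^*)}dU.$$
Give the Lie algebra the norm $|\Xi|^2=\frac{\beta N}2\Tr\Xi\Xi^*$. The Ricci curvature of the group is then at least a positive constant \cite[Appendix F]{AGZ}. The Hessian of $U\mapsto H^1(UXU^*)$ is $O(\eta)$. So for small $\eta$ the measure proportional to $e^{-H^1(UXU^*)}dU$ satisfies a Poincar\'e inequality with a bounded constant. For $Y\in\Ha_N^d$, the function
$$U\mapsto\langle\nabla H^1(UXU^*),UYU^*\rangle$$
has gradient at most $C\eta|Y|$, because $|[\Xi,X]|\le C\|X\||\Xi|$ and $|\langle\xi,[\Xi,Y]\rangle|\le C\|\xi\||\Xi||Y|$. Now $\Hess\bar H^1(Y,Y)$ is an average of Hessians of $H^1$ minus the variance of this function. Hence $\Hess(H^0+\bar H^1)\ge c_0/2$ for small $\eta$.

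By Pr\'ekopa's theorem, the marginal law of $X_k$ under the averaged measure is $c_0/2$-uniformly log-concave. By Caffarelli's theorem \cite{Caf}, the Brenier map $S$ from the law of $G$ to this marginal is $C_2$-Lipschitz. By uniqueness $S$ is the gradient of an invariant convex function, so it sends ${\rm diag}(x)$ to a diagonal matrix ${\rm diag}(\lambda)$. Compare ${\rm diag}(x)$ with the matrix in which $x_i$ and $x_j$ are exchanged. Monotonicity and the Lipschitz bound give $0\le(\lambda_j-\lambda_i)/(x_j-x_i)\le C_2$. We conclude by taking expectations.
\end{proof}

The measures in Lemma \ref{lem:caff} are uniformly log-concave, so they satisfy condition (b) of Theorem \ref{thm:deformed}. Each eigenvalue is $CN^{-1/2}$-Lipschitz. Thus, for any fixed $\eps>0$,
\begin{equation}\label{conc}
\max_i|\lambda_i-\E\lambda_i|\le\eps\quad\text{with probability at least }1-e^{-cN}.
\end{equation}
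If $\|\nabla H^1\|\le\eta'$ on $\Omega_{\delta/2}$, Cauchy's estimate bounds $\Hess H^1$ on $\Omega$ by $C\eta'$ as an operator for $\|\cdot\|$, and hence bounds its eigenvalues. By \eqref{approx}, the lemma therefore applies to $H^1=H-H^0$ and to $H^1=\widetilde H_t-H^0$, once $a_0$ and $t$ are small.

We first apply it to $\PP^N$. Integration by parts on the convex set $\Omega$ gives $\E\langle\nabla H(X),X\rangle\le\dim\Ha_N^d$, while convexity gives $\langle\nabla H(X),X\rangle\ge\frac{c_0}2|X|^2-|\nabla H(0)||X|$. So $\E\tr X_k^2$ is bounded in terms of $d$, $c_0$ and $\|\nabla H^0(0)\|$. By the lemma, the numbers $\E\lambda_i$ lie in an interval of length $5C_2$. With \eqref{conc}, this shows that $\|X\|\le M_0-1$ with probability at least $1-e^{-cN}$, for a constant $M_0$ as in the statement.

Fix $t$ small, and let $\mathbb Q$ be the probability measure proportional to $e^{-\widetilde H_t(A)}1_{\Omega'}dA$. By (R1) and \eqref{reversal}, $\PP^N$ is within total variation distance $Ce^{-cN}$ of the law of $A+\Gamma_t$, where now $A\sim\mathbb Q$ is independent of $\Gamma$.

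Let $\mathcal C$ be the compact set of $C_2$-Lipschitz maps $\phi:[-2,2]\to[-M,M]$. For $\phi\in\mathcal C$, the measure $\nu=\phi_\#\sigma$ is supported on an interval or a point, and
$$F_\nu(\phi(u))\ge C_2^{-2}\int\frac{d\sigma(y)}{(u-y)^2}=\infty\qquad\forall\,u\in[-2,2].$$
Outside the support $F'_\nu\neq0$. So $\nu$ is $t$-regular with a single component. Let $\eps(\phi)$ be given by Lemma \ref{lem:reg}, and cover $\mathcal C$ by finitely many balls with centers $\phi$ and radii $\eps(\phi)/3$.

Apply Lemma \ref{lem:caff} to $\mathbb Q$. Since $\max_i|\E_{\G_N}x_i-\gamma_i|\to0$, the eigenvalues of $A_k$ satisfy $\max_i|\E\lambda_i-\phi_{N,k}(\gamma_i)|\to0$ for some $\phi_{N,k}\in\mathcal C$. Choose a ball of the cover containing $\phi_{N,k}$, with center $\phi_k$. By \eqref{conc}, $\mu_{A_k}\in\Va_{\eps(\phi_k)}((\phi_k)_\#\sigma)$ for all $k$ with probability at least $1-e^{-cN}$. Conditioning $\mathbb Q$ on this event gives (a) and preserves (b). Finally, $\PP^N$ has density at most $e^{CN^2}$ with respect to the law of $G$, since $H-|X|^2/2$ oscillates by at most $CN^2$ on $\Omega$. There are finitely many choices of centers, so Theorem \ref{thm:deformed} applies with uniform constants.\qed

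\subsection{General potentials: proof of Theorem \ref{thm:general}}
Fix $t$ so small that the condition in (R1) holds in a neighborhood of the phase. We claim that there are compactly supported probability measures $\nu_k^*$ with the following property. For every $\eps>0$, setting
$$\mathcal G_\eps:=\{A\in\Omega':\mu_{A_k}\in\Va_\eps(\nu_k^*)\ \ \forall\,k\},$$
there is a neighborhood $\mathcal U$ of the phase such that
\begin{equation}\label{claim}
{\rm Prob}\big(\mathcal S\cap\{A\in\mathcal G_\eps\}\,\big|\,X\big)\ge1-e^{-cN}\qquad\text{whenever }(X,B)\in\mathcal U.
\end{equation}

A \emph{trace polynomial} is a polynomial in the matrices and in the normalized traces of their monomials. Consider the class of sequences of holomorphic maps on $\Omega_\delta$ such that, for all $\delta'<\delta$ and $\eps'>0$, they lie within $\eps'$ of a fixed trace polynomial in $(X,B)$, uniformly on $\Omega_{\delta'}$ for large $N$. This class contains $\xi_0$, by truncation of $V$ and Runge's theorem for $W_k'$. By Cauchy's estimate it is stable under $(\xi,\xi')\mapsto\DD\xi[\xi']$. It is also stable under $\Delta\xi=\E\,\DD^2\xi[G,G]$, because the Laplacian of a trace polynomial is a trace polynomial up to $O(1/N)$. By \eqref{burgers} it contains every $\xi_j$. Lemma \ref{lem:series} then shows that $\nabla\widetilde H_s$ can be approximated in the same way on $\Omega$.

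The drift in \eqref{reverse} is Lipschitz in $(s,Y)$ for $\|\cdot\|$, uniformly in $N$. Run its Euler scheme with $l$ steps, replacing the drift at each step by an approximating self-adjoint trace polynomial. With probability at least $1-e^{-cN}$, $\Gamma$ moves by at most $3\sqrt{t/l}$ during each step. By Gronwall's lemma, for every $\eps'>0$ there are therefore $l$ and a tuple of trace polynomials $\mathsf P$ such that, given $X$ as in (R1),
\begin{equation}\label{euler}
\|A-\mathsf P(X,B,G_1,\dots,G_l)\|\le\eps'\quad\text{with probability at least }1-e^{-cN}.
\end{equation}
Here the $G_j$ are the normalized increments of $\Gamma$.

We now use strong asymptotic freeness, due to Male \cite{Ma} for $\beta=2$ and to Fan, Sun and Wang \cite{FSW} for $\beta=1$. If the traces and norms of all polynomials in a deterministic sequence $(X,B)$ converge to those of $(\mathbf x,\mathbf b)$, then the same holds almost surely for $(X,B,G_1,\dots,G_l)$. The limits of the $G_j$ are free semicircular variables, free from $(\mathbf x,\mathbf b)$. So the spectral measure of $\mathsf P_k$ converges to a measure $\nu_k^{\eps'}$ which does not depend on the sequence, and its spectrum converges to $\supp\nu_k^{\eps'}$. By \eqref{euler} and Weyl's inequality, these measures are Cauchy for the $\infty$-Wasserstein distance as $\eps'\to0$. Their limit $\nu_k^*$ is within distance $\eps'$ of $\nu_k^{\eps'}$.

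Take $\eps'=\eps/4$. The phase has a countable base of neighborhoods. Arguing by contradiction along sequences, we find $\mathcal U$ such that, for $(X,B)\in\mathcal U$, we have $\mu_{\mathsf P_k}\in\Va_{\eps/2}(\nu_k^*)$ for all $k$ with probability at least $3/4$. On $\{\max_j\|G_j\|\le3\}$, the map $(G_j)\mapsto\mathsf P$ is $CN^{-1/2}$-Lipschitz from $|\cdot|$ to $\|\cdot\|$. Gaussian concentration then gives $\mu_{\mathsf P_k}\in\Va_{3\eps/4}(\nu_k^*)$ with probability at least $1-e^{-cN}$. With \eqref{euler} and (R1), this proves \eqref{claim}.

Next we identify $\nu_k^*\boxplus\sigma_t$. By the definition of a phase, the event
$$\{(X,B)\in\mathcal U\}\cap\mathcal S\cap\{A\in\mathcal G_\eps\}$$
has probability bounded below along a subsequence. By (R2), given $\mathcal S$ and $A\in\mathcal G_\eps$, the measure $\mu_{X_k}$ is close to $\mu_{A_k}\boxplus\sigma_t$ with probability tending to one, uniformly in $A$. Letting $\eps\to0$ and shrinking $\mathcal U$, we see that $\nu_k^*\boxplus\sigma_t$ is the law of $\mathbf x_k$. By Lemma \ref{lem:converse}, $\nu_k^*$ is $t$-regular.

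Now fix $\eps$ as in Lemma \ref{lem:reg}, and $\mathcal U$ as in \eqref{claim}. Let $m_N$ be the law of $A$ restricted to $\mathcal S\cap\{A\in\mathcal G_\eps\}$, and let $\PP^N_{\rm rest}$ be the law of $X$ restricted to the complementary event. The bound on $\PP^N_{\rm rest}$ is \eqref{claim}. By (R2), Theorem \ref{thm:deformed} applies to each $\PP_A^N$, with $A$ deterministic.\qed

\section{Appendix: concentration estimates}\label{sec:app}

We prove Lemma \ref{lem:apriori}. It suffices to treat one matrix $X_s=A+\Gamma_s$. Let $L_s:=\mu_{X_s}$, $\mu_s:=(\E\mu_A)\boxplus\sigma_s$ and $\Na_s:=N(L_s-\mu_s)$. With probability at least $1-e^{-cN}$ we have $\sup_{s\le t}\|X_s\|\le C$. Since $|\nabla\Tr f|\le\sqrt2\|f'\|_\infty$, condition (b) and Gaussian concentration give
\begin{equation}\label{herbst}
\|\Na_s(f)-\E\Na_s(f)\|_{L^p}\le C\sqrt p\,\|f'\|_\infty.
\end{equation}
By It\^o's formula,
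\begin{equation}\label{ito}
d\Tr f(X_s)=\Big[\frac N2\iint\frac{f'(x)-f'(y)}{x-y}\,dL_s(x)\,dL_s(y)+\Big(\frac1\beta-\frac12\Big)L_s(f'')\Big]ds+d\mathfrak m_s,
\end{equation}
where $\mathfrak m$ is a martingale whose quadratic variation is at most $2s\|f'\|_\infty^2$. The quantity $N\mu_s(f)$ satisfies the same equation with only the first term.

\smallskip
\emph{Step 1: the mean.} Let $\bar g_s:=\E g_{L_s}$ and $0<\eta\le1$. By \eqref{ito} and \eqref{herbst},
$$\partial_s\bar g_s=-\bar g_s\bar g_s'+O(\epsilon)\quad\text{on }\{\Im z\ge\eta\},\qquad \epsilon:=N^{-1}\eta^{-5}.$$
Given $z$ with $\Im z=\eta$, solve $\dot z_r=\bar g_r(z_r)$ backward from $z_s=z$. Then $\Im z_r\ge\eta$ and $\bar g_r(z_r)=g_{\mu_0}(z_0)+O(\epsilon)$ for $r\le s$. Hence $z_0+sg_{\mu_0}(z_0)=z+O(\epsilon)$. If $\epsilon\le c\eta$, then \eqref{subord} gives
$$|\bar g_s(z)-g_{\mu_s}(z)|\le CN^{-1}\eta^{-7}.$$
Otherwise this bound is trivial. The Helffer--Sj\"ostrand formula now yields $|\E\Na_s(f)|\le C\|f\|_{C^8}$ for $f$ supported in a fixed compact set. The bound on $\|X_s\|$ removes the restriction on the support.

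\smallskip
\emph{Step 2: uniformity in time.} Write $\hat\Na_s(\zeta):=\Na_s(e^{i\zeta\cdot})$. By Step 1 and \eqref{herbst}, $\|\hat\Na_s(\zeta)\|_{L^p}\le C\sqrt p\,(1+|\zeta|)^8$. For $f=e^{i\zeta\cdot}$, the divided difference in \eqref{ito} is $-\zeta^2\int_0^1e^{i\theta\zeta x}e^{i(1-\theta)\zeta y}d\theta$. So the drift of $\hat\Na_s(\zeta)$ is bounded by $\zeta^2(1+\int_0^1|\hat\Na_s(\theta\zeta)|\,d\theta)$. Integrating in time gives
$$\Big\|\sup_{s\le t}|\hat\Na_s(\zeta)|\Big\|_{L^p}\le C\sqrt p\,(1+|\zeta|)^{10}.$$
When $\|X_s\|\le C$, we have $\|\Na_s\|_*\le C\int|\hat\Na_s(\zeta)|(1+|\zeta|)^{-20}d\zeta$. Therefore
\begin{equation}\label{modes}
{\rm Prob}\Big(\sup_{s\le t}\|\Na_s\|_*>\Lambda\Big)\le Ce^{-c\Lambda^2}+e^{-cN}.
\end{equation}

\emph{Step 3: absence of outliers.} We use \cite[Theorem 2.1]{BBvH}. Let $X$ be a self-adjoint Gaussian matrix, let $v^2$ be the norm of the covariance matrix of its entries, and let $\varsigma^2:=\|\E(X-\E X)^2\|$. With probability at least $1-e^{-u^2}$, the spectrum of $X$ lies within $C(\sqrt{v\varsigma}\,(\log N)^{3/4}+vu)$ of the spectrum of the operator obtained by replacing its independent Gaussian variables by free semicircular ones.

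Condition on $A$, which we may take diagonal. For $X_s$ we have $v\le CN^{-1/2}$ and $\varsigma\le C$. If $\beta=2$, the free operator has law $\mu_A\boxplus\sigma_s$. If $\beta=1$, write $\Gamma_s$ as a symmetric matrix with all variances $s/N$ plus an independent diagonal matrix. The latter has norm at most $N^{-1/4}$ with probability at least $1-e^{-N^c}$, and without it the free operator again has law $\mu_A\boxplus\sigma_s$.

We apply this with $u=N^{1/4}$ at $N$ equally spaced times. Between consecutive times, $X_s$ and $\supp(\mu_A\boxplus\sigma_s)$ move by at most $CN^{-1/2}$, outside an event of probability $e^{-cN}$. So with probability at least $1-e^{-N^c}$, the spectrum of $X_s$ is within $N^{-1/5}$ of $\supp(\mu_A\boxplus\sigma_s)$ for all $s\le t$. On this event no eigenvalue crosses the curves of Lemma \ref{lem:reg}(ii). Hence exactly $n_\alpha$ eigenvalues lie near band $\alpha$ for $s\ge s_0$.

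\smallskip
\emph{Step 4: conclusion.} Use \eqref{modes} with $\Lambda=\sqrt N$, both as it stands and conditionally on $A$. With probability at least $1-e^{-cN}$, the distribution functions of $L_s$, $\mu_s$ and $\mu_A\boxplus\sigma_s$ differ by at most $N^{-c}$ for all $s\in[s_0,t]$. By Lemma \ref{lem:reg}, the last two measures have the same band masses and uniform square root edges. So their edges differ by at most $N^{-c}$, with a smaller $c$. Together with Step 3, this gives $x(s)\in\mathcal K$ for all $s\in[s_0,t]$ with probability at least $1-e^{-N^c}$, provided $\kappa$ is small.

On $\mathcal K$ the bands are separated, so $\|\Ma\|_*\le C\|\Na_s\|_*$. The first assertion of the lemma now follows from \eqref{modes}, with $\Lambda_*$ a small power of $N$. The second is the case $A=0$, $t=1$, applied in each dimension $n_\alpha$.\qed

\end{document}
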